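# An Almost Linear Size Edit Distance Sketch for Strings of Any Length

Claude

*Autonomous unpublished manuscript*

## Abstract

A sketching scheme for edit distance with threshold $k$ compresses each string separately, using public randomness. Two sketches must reveal the edit distance of the strings if it is at most $k$, and otherwise reveal that it is larger. Koucký and Saks (STOC 2024) obtained sketches of size $k2^{O(\sqrt{\log n\log\log n})}$ for strings of length at most $n$. We give sketches of $k2^{O(\sqrt{\log k\log\log k})}$ bits for constant error probability, with no dependence on the length or the alphabet. With an extra factor of $\log^2 n$ in size, the sketches also yield an optimal sequence of edit operations. All algorithms run in polynomial time. Along the way we embed edit distance truncated at $k$, on strings of unbounded length, into $L_1$ with distortion $2^{O(\sqrt{\log k\log\log k})}$.

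## 1 Introduction

The *edit distance* $\mathrm{ED}(x,y)$ is the least number of single-letter insertions, deletions and substitutions that turn $x$ into $y$. For strings of length at most $n$ it can be found in time $O(n^2)$ [WF74], or in time $O(n+k^2)$ when it is at most $k$ [LMS98].

We study the setting in which the two strings are never seen together. A *sketching algorithm* with threshold $k$ maps one string to a short sketch. A *recovery algorithm* receives the sketches of $x$ and $y$, and must report $\mathrm{ED}(x,y)$ if it is at most $k$ and LARGE otherwise. All three computations share a public random string.

Belazzougui and Zhang [BZ16] achieved size $\tilde O(k^8)$, where $\tilde O$ hides powers of $\log n$. Jin, Nelson and Wu [JNW21] reduced this to $\tilde O(k^3)$. They also proved lower bounds of $\Omega(k)$ bits for the distance and $\Omega(k\log(n/k))$ bits for the edit operations. Size $\tilde O(k^2)$ was reached by Kociumaka, Porat and Starikovskaya [KPS21] and by Bhattacharya and Koucký [BK23]. Koucký and Saks [KS24] then obtained size $k\,\gamma(n)^{O(1)}$, where throughout

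$$\gamma(t)=2^{\sqrt{\log t\,\log\log t}}.$$

All of these upper bounds grow with $n$. The factor $\gamma(n)^{O(1)}$ comes from the Ostrovsky–Rabani embedding of edit distance into $\ell_1$ [OR07]. Koucký and Saks noted that a better embedding would shrink their sketch, but a recent preprint [OAI26] shows that distortion $\gamma(n)^{\Omega(1)}$ is necessary. We remove the dependence on $n$ nonetheless.

**Theorem 1.1 (Sketch for edit distance).** *Let $k\ge 4$.*

1. *There is a sketching scheme with sketches of $k\,\gamma(k)^{O(1)}$ bits such that, for any strings $x,y$, with probability at least $2/3$ the recovery algorithm outputs $\mathrm{ED}(x,y)$ if $\mathrm{ED}(x,y)\le k$ and LARGE otherwise. Sketching takes time polynomial in $k$ and the input size. Recovery takes time $k^{O(1)}$.*
2. *For strings of length at most $n$, where $n\ge k$, over an alphabet of size $n^{O(1)}$, sketches of $k\,\gamma(k)^{O(1)}\log^2 n$ bits suffice to output in addition an optimal sequence of edit operations. Both algorithms take time $n^{O(1)}$.*

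A majority vote over $O(\log n)$ copies gives the error probability $1/n$ of [KS24]. Even then, for every $k=n^{o(1)}$ the factor multiplying $k$ drops from $\gamma(n)^{O(1)}$ to $\gamma(n)^{o(1)}$. For $k=n^{\Omega(1)}$ the two bounds have the same form. We have not optimized running times, and our recovery algorithm can be slower than theirs.

For Hamming distance, $O(k\log k)$ bits suffice at any length [HSZZ06]. Few problems are known to have communication cost independent of the input length (see [FGHH24]), and we know of no earlier exact edit distance sketch whose size depends on $k$ alone.

Our main tool also gives an embedding. Write $\mathrm{ED}_k=\min(\mathrm{ED},k)$, which is a metric.

**Theorem 1.2.** *The metric $\mathrm{ED}_k$ on the set of all strings embeds into $L_1$ with distortion $\gamma(k)^{O(1)}$.*

By [OAI26], applied to strings of length at most $k$, this is optimal up to the constant in the exponent.

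Whether sketches of size $\tilde O(k)$ exist remains open. Section 9 shows that the factor $\gamma(k)^{\Omega(1)}$ is unavoidable for the kind of encoding behind Theorem 1.1(2).

## 2 Our technique

*Earlier ideas.* From [BK23] we take the idea of cutting a string into fragments with small grammars. From [KS24] we take three more:

- The cutting is repeated at decreasing scales.
- Each grammar is watermarked with a fingerprint that separates far fragments and rarely separates close ones.
- The data below each fragment is compressed, which limits the damage done by a bad cut.

The obstacle is that a fragment with a small grammar can be arbitrarily long. Its length enters both the quality of the fingerprint and the number of bits in the grammar.

*Tame pieces.* We first cut the input into pieces that are periodic outside $k^{O(1)}$ positions. The cuts are chosen by hashing aperiodic windows, in the spirit of synchronizing sets [KK19].

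*Shortening one string at a time.* When both strings are available, long periodic stretches can be shortened without changing a small edit distance [DGHKS23]. We must shorten each string alone, although one edit may split a long stretch in two. We give each aperiodic region a weight, namely the cost of making it periodic, and let a weighted random search tree [SA96] choose its new location. One edit then relocates regions of expected total weight $O(\log k)$. The shortened string has length $k^{O(1)}$, and we apply the Ostrovsky–Rabani fingerprint to it.

*Recovering a distance without lengths.* The recovery algorithm learns the aperiodic regions of two fragments, and which of them sit at the same location. It does not learn how the other regions interleave. We prove that the interleaving does not affect a small edit distance, so the algorithm may choose one freely.

*A shallow recursion.* Successive scales differ by a factor of about $\gamma(k)$, so there are only $O(\sqrt{\log k/\log\log k})$ of them. We can therefore afford a majority vote at every scale. This replaces the hierarchical mismatch recovery of [KS24] by an induction that needs no locations.

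## 3 Preliminaries

### 3.1 Strings, alignments and decompositions

The *positions* of a string $u$ are $0,\dots,|u|$, and $u(a,b]$ is the substring between positions $a$ and $b$. Logarithms are binary. The *difference* of sets $X,Y$ is the pair $(X\setminus Y,\,Y\setminus X)$.

An *alignment* of $u$ and $v$ is a path from $(0,0)$ to $(|u|,|v|)$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. A diagonal step over equal letters is a *match*, and any other step is an *edit*. The *cost* is the number of edits, and the least cost is $\mathrm{ED}(u,v)$.

As in [KS24], the *canonical* alignment is the lexicographically first optimal one under a fixed order of the three steps. The *script* lists its edits with their coordinates and letters.

Decompositions $u=u_0\cdots u_r$ and $v=v_0\cdots v_{r'}$ are *compatible* if $r=r'$ and the canonical alignment visits every point $(|u_0\cdots u_i|,|v_0\cdots v_i|)$. By an exchange argument, it is then the concatenation of the canonical alignments of the pairs $(u_i,v_i)$. In particular $\mathrm{ED}(u,v)=\sum_i\mathrm{ED}(u_i,v_i)$.

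A letter is *exposed* if it is adjacent to the position, in its string, at which some edit of the canonical alignment starts. At most $4\,\mathrm{ED}(u,v)$ letters are exposed. In compatible decompositions, each nonempty member of an unequal pair contains an exposed letter.

### 3.2 Periodicity

Fix an integer $K$ larger than a suitable absolute constant, and put

$$P=K^3,\qquad W=4K^4,\qquad m=K^7,\qquad M=K^{13}.$$

We call a string *periodic* if it has a period of at most $P$. If such a string has length at least $2P$ and least period $p$, its *root* is its lexicographically least substring of length $p$. We use three standard consequences of the Fine–Wilf theorem [FW65].

**Proposition 3.1.**

1. *All substrings of length at least $2P$ of a periodic string have the same root.*
2. *If two periodic substrings overlap in at least $2P$ letters, their union is periodic.*
3. *In a periodic string, the part between the starting positions of two occurrences of the root is a power of the root.*

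A *window* is an occurrence of a substring of length $4P$. A string is *tame* if it has at most $m$ aperiodic windows. Substrings of tame strings are tame, and one edit creates at most $4P$ aperiodic windows.

A position is *regular* if it is the centre of a periodic window, and *irregular* otherwise. The irregular positions are the centres of aperiodic windows together with at most $4P$ positions at the two ends. By Proposition 3.1(2), $u(a,b]$ is periodic whenever all positions strictly between $a$ and $b$ are regular.

**Lemma 3.2.** *Let $\mathcal A$ be an alignment of $u$ and $v$ of cost less than $K$.*

1. *Any $3KP$ consecutive letters of $u$ include $3P$ letters covered by consecutive matches.*
2. *If $u(a,a+W]$ and $v(a,a+W]$ are both periodic, they have the same root. Moreover, $\mathcal A$ visits a point $(i,j)$ such that the root occurs at $i$ in $u$ and at $j$ in $v$, both times inside $(a,a+W]$.*

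*Proof.* Among $K$ disjoint intervals of length $3P$, one is free of edits. This proves (1). Apply (1) inside $(a+K,a+W-K]$. The matched copy is displaced by less than $K$, so the two periodic strings share a substring of length $3P$ along $\mathcal A$. This substring determines their roots and contains an occurrence of the root. ∎

We call $(i,j)$ a *synchronization point*.

### 3.3 Randomized functions and computational considerations

We describe the algorithms with fully random functions and uniform real numbers. Sketching two strings evaluates these functions at polynomially many arguments of polynomial size, so hash families of polynomial independence give the same distribution. Truncating the real numbers and sampling probabilities to polynomially many bits changes an execution with negligible probability. The length of the public random string may depend on a bound on the input size, but the size of the sketch in Theorem 1.1(1) does not.

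## 4 Three auxiliary procedures

### 4.1 The Ostrovsky–Rabani fingerprint

**Theorem 4.1** ([OR07]; see [KS24, Theorem 4.2]). *For all $N\ge4$ and $t\ge1$ there is a polynomial-time randomized function $\mathrm{OR}_t$ on strings of length at most $N$ such that*

- *$\Pr[\mathrm{OR}_t(u)\ne \mathrm{OR}_t(v)]\le\gamma(N)^{O(1)}\,\mathrm{ED}(u,v)/t$ for all $u,v$;*
- *$\Pr[\mathrm{OR}_t(u)=\mathrm{OR}_t(v)]\le 3/N$ if $\mathrm{ED}(u,v)\ge t$.*

The cited statement assumes $N^3$ letters and has error $N^{-4}$. For other alphabets, first hash the letters to $N^3$ values. This never increases a distance, and it is injective on the letters of two given strings with probability at least $1-2/N$.

### 4.2 Lookup tables

We use invertible Bloom lookup tables.

**Theorem 4.2** ([EG11, GM11]). *For all $\kappa$ and $w$ there is a randomized function $\mathrm{tab}_\kappa$ from finite multisets of $w$-bit items to tables with $O(\kappa)$ entries. Each entry is an element of an abelian group and takes $O(w+\log\kappa)$ bits. Furthermore:*

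1. *$\mathrm{tab}_\kappa$ is additive, and the table of one item has $O(1)$ nonzero entries.*
2. *If $X,Y$ are disjoint sets with $|X|+|Y|\le\kappa$, a polynomial-time listing procedure recovers $(X,Y)$ from $\mathrm{tab}_\kappa(X)-\mathrm{tab}_\kappa(Y)$ with probability at least $0.99$.*

Listing extracts each item from a different entry, and random checksums make all occupied entries nonzero with high probability. We may therefore stop the procedure before it returns more items than there are nonzero entries.

### 4.3 Locally consistent parsing

We use randomized recompression [Jeż15, GKKŁS18]. Let $H=\Theta(\log K)$ be a multiple of $4$ with $(3/4)^{H/4}\le K^{-14}$.

The *parse* of $u$ has levels $0,\dots,H$. Each level partitions $u$ into *nodes*, and each node carries a *symbol*. At level $0$ the nodes and symbols are the letters. Level $j$ arises from level $j-1$ as follows.

- If $j$ is odd, each maximal run of $e\ge2$ nodes with the same symbol $A$ becomes one node with symbol $(j,A,e)$.
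- If $j$ is even, a fresh random function declares each symbol *left* or *right*. A left $A$ followed by a right $B$ becomes one node with symbol $(j,A,B)$.

Other nodes are carried over unchanged. The nodes of level $H$ are the *top nodes*. Let $\mathrm{Sym}(u)$ be the set of all symbols in the parse. A symbol $A$ determines the substring below it, whose length we denote by $|A|$.

Suppose $u(a,a+\ell]=v(b,b+\ell]$. A *twin* of a node of $u$ inside $(a,a+\ell]$ is a node of $v$ with the same level and symbol, in the location shifted by $b-a$.

**Lemma 4.3.** *For every choice of the randomness, all but at most $2j$ of the level-$j$ nodes of $u$ that meet $(a,a+\ell]$ lie inside it and have twins.*

*Proof.* We maintain a consecutive sequence of twinned nodes, the core. At level $0$ it is the whole interval. Whether two neighbours merge depends only on their symbols. Hence the level-$j$ nodes meeting the previous core have twins, except possibly the first and the last. Discard these two to get the new core. Every remaining node that meets the interval contains a previous non-core node that meets it. So the number of non-core nodes grows by at most two. ∎

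**Corollary 4.4.** *Fix an alignment of $u$ and $v$ of cost $d\ge1$. With at most $6H^2d$ exceptions, every node of either string lies in a stretch of consecutive matches and has a twin along that stretch. Hence $|\mathrm{Sym}(u)\triangle\mathrm{Sym}(v)|\le6H^2\,\mathrm{ED}(u,v)$.*

*Proof.* In each string, at most $d(H+1)$ nodes contain an unmatched letter. Each of the at most $d+1$ maximal stretches of matches adds at most $H(H+1)$ exceptions. ∎

The next lemma explains why $O(\log K)$ levels suffice at any length.

**Lemma 4.5.** *A tame string has at most one top node with probability at least $1-K^{-2}$.*

*Proof.* Call the right end of a node a *boundary*. After an odd level, neighbouring symbols differ. So an interior boundary survives an odd level and the following even level with conditional probability at most $3/4$. It survives $j=H/2$ levels with probability at most $K^{-14}$.

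The irregular positions divide the string into at most $2m$ periodic factors. Put $\ell=(2j+1)P$. In each factor $(a,b]$ longer than $\ell$, watch the positions in $(a,a+\ell]$. At most $K^{11}$ positions are watched, so with probability at least $1-K^{-3}$ none of them is a level-$j$ boundary. Assume this.

Let such a factor have period $p\le P$. Divide its level-$j$ boundaries into maximal progressions of step $p$.

- No progression has $2j+1$ terms. The substring spanned by these terms would also occur inside $(a,a+\ell]$, and Lemma 4.3 would put a boundary there.
- There are at most $2j+p$ progressions. This follows from Lemma 4.3 applied to the equal substrings at $(a,b-p]$ and $(a+p,b]$.

Thus every factor has at most $\max(\ell,2j(2j+P))$ boundaries at level $j$, and there are at most $K^{11}$ in total. The remaining $j$ levels erase all interior ones with probability at least $1-K^{-3}$. ∎

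## 5 Threshold fingerprints for strings of any length

This section proves the following theorem.

**Theorem 5.1.** *There is $D=\gamma(K)^{O(1)}$ such that for every integer $1\le t\le K$ there is a polynomial-time randomized function $F_t$, defined on all strings and with values of $O(\log K)$ bits, satisfying*

1. *$\Pr[F_t(x)\ne F_t(y)]\le D\cdot\mathrm{ED}(x,y)/t$ for all $x,y$;*
2. *$\Pr[F_t(x)=F_t(y)]\le K^{-3}$ if $\mathrm{ED}(x,y)\ge t$.*

### 5.1 Cutting a string into tame pieces

The procedure CUT works in rounds. Each round has fresh randomness, shared by all inputs. Let $z$ be the suffix not yet consumed. Choose $\sigma\in\{0,\dots,P-1\}$ uniformly, and give the window $z(i,i+4P]$ the *key*

$$\big(\lfloor(i+\sigma)/P\rfloor,\ z(i,i+4P]\big).$$

Select each possible key independently with probability $P^{-2}$, and examine the aperiodic windows of $z$ from left to right. The next *piece* ends at the right end of the first one whose key is selected. If there is none, then $z$, which may be empty, is the last piece.

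Distinct aperiodic windows of $z$ have distinct keys, because equal windows at distance less than $P$ are periodic.

**Lemma 5.2.** *Let $d=\mathrm{ED}(x,y)\le K$. With probability at least $1-d/K$, the decompositions of $x$ and $y$ into pieces are compatible, and both pieces of every unequal pair are tame.*

*Proof.* Let $\mathcal A$ be the canonical alignment. A round *succeeds* if it produces the last piece of both strings, or if it cuts both at a point of $\mathcal A$.

Suppose all earlier rounds succeeded, leaving suffixes $z,z'$. If no edit remains, the round succeeds. Otherwise let $w$ be the common prefix matched before the next edit. If an aperiodic window inside $w$ is selected, the round again succeeds. In the remaining case call the round *active*. A successful active round passes an edit, so at most $d$ rounds are active up to and including the first failure.

The probability of being active does not depend on $\sigma$. Conditioned on this event, $\sigma$ is uniform, and the aperiodic windows of $z$ not inside $w$ are selected independently of each other and of $\sigma$.

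Call such a window *bad* unless consecutive matches of $\mathcal A$ map it to a window of $z'$ with the same key. At most $4Pd$ windows are disturbed by an edit. Any other window is displaced by at most $d$, so it is bad with probability at most $d/P$ over $\sigma$. The first selected window of $z$ is therefore bad with probability at most $4Pd/P^2+d/P=5d/P$. The same holds for $z'$.

If neither string has a bad first selected window, then either neither has a selected window, or by monotonicity of $\mathcal A$ their first selected windows correspond. In both cases the round succeeds. So compatibility fails with probability at most $10d^2/P$.

For tameness, fix a letter of $x$ or $y$. If its piece is not tame, then either the last $\lfloor m/3\rfloor$ aperiodic windows before the letter, or the first $\lfloor m/3\rfloor$ after it, were all examined and rejected. Every examination uses a fresh coin, so this has probability at most $2e^{-K/4}$. Summing over the exposed letters, the total failure probability is at most $10d^2/P+8de^{-K/4}\le d/K$. ∎

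### 5.2 Changing the lengths of periodic stretches

A *frame* of $u$ is a decomposition $u=C_0G_1C_1\cdots G_rC_r$ into *blocks* $C_i$ and possibly empty *gaps* $G_i$, subject to two conditions.

- If $r>0$, each block has length at least $2W$.
- Each gap, together with the $W$ letters on either side, is periodic.

These flanking strings of length $W$ are the *margins*. Their common root is the root of the gap.

A *refill* is a framed string with the same blocks. By Proposition 3.1, the possible lengths of a gap in a refill are exactly the nonnegative integers congruent to its present length modulo the length of its root. The length determines the contents.

Two framed strings are *in register* under a one-to-one pairing of some of their blocks if:

- the first blocks are paired, and so are the last blocks;
- paired blocks start at the same position and, unless they are last, have the same length;
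- each unpaired block occupies an interval inside a gap of the other string.

**Lemma 5.3.** *Let $u,v$ be in register.*

1. *If $\mathrm{ED}(u,v)<K$, all gaps of $u$ and $v$ between two consecutive pairs have the same root.*
2. *If refills $u',v'$ are in register under the same pairing, then $\mathrm{ED}_K(u',v')=\mathrm{ED}_K(u,v)$.*

Part (2) allows the unpaired blocks of $u'$ and $v'$ to interleave differently from those of $u$ and $v$.

*Proof.* By symmetry it suffices to take an alignment $\mathcal A$ of $u,v$ of cost $d<K$, and to prove (1) and $\mathrm{ED}(u',v')\le d$. Both strings are periodic on the interval occupied by any margin, and any two such intervals are equal or disjoint. Use Lemma 3.2 to choose a synchronization point in each.

Fix two consecutive pairs. Successive gaps of $u$ between them are separated by an unpaired block. That block lies in a gap of $v$, so both its margins have the root of that gap. Hence these gaps of $u$ share a root, and likewise for $v$. The two roots agree on the margin of the first pair. This proves (1). Call the common root $V$.

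Cut $\mathcal A$ at the synchronization points in paired blocks. The portions inside paired blocks can be reused for $u',v'$. Consider the portion leading from our first pair to the second. It aligns a substring $a$ of $u$ with a substring $b$ of $v$. Cutting at the same places within the blocks of $u',v'$ gives substrings $a',b'$. Since paired blocks start together in both settings,

$$|a'|-|b'|=|a|-|b|.$$

The other synchronization points divide this portion into parts aligning $a_i$ with $b_i$. They are of three kinds:

- (i) $a_i$ lies inside an unpaired block of $u$. Then $b_i$ is a power of $V$.
- (ii) $b_i$ lies inside an unpaired block of $v$. Then $a_i$ is a power of $V$.
- (iii) All other parts.

The string $a'$ consists of the strings $a_i$ of kind (i) separated by powers of $V$. Applying the edits of those parts turns $a'$ into a power of $V$. Similarly, the reversed edits of the parts of kind (ii) turn $b'$ into a power of $V$.

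By the displayed equality, the lengths of these two powers differ by the sum of $|a_i|-|b_i|$ over the parts of kind (iii). Their edit distance is the absolute value of this sum, which is at most the cost of those parts. Thus $\mathrm{ED}(a',b')$ is at most the cost of the whole portion. Summing over all portions finishes the proof. ∎

### 5.3 Shortening a string

Choose $\rho\in\{0,\dots,M-1\}$ uniformly and draw a grid with a *line* at each integer $sM-\rho$. For $0\le s\le\lfloor(|u|+\rho)/M\rfloor$, *cell* $s$ of $u$ is the part between lines $s$ and $s+1$. A cell is *busy* if it contains an irregular position, so the first and last cells are busy.

The grid is *$r$-clear* for $u$ if every irregular position is more than $r$ away from every line. Assume for now that it is $2W$-clear. Any set $S$ of cells that includes the busy ones is then the set of blocks of a frame.

A *labeling* for $u$ is a strictly increasing function $\lambda:S\to\mathbb Z$ on such a set. It defines a refill $u^\lambda$ as follows. Put $\theta(s)=(2\lambda(s)-s)M$. If the gap between consecutive cells $s<s'$ of $S$ has a root of length $p$, its new length is

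$$(s'-s-1)M+p\lfloor\theta(s')/p\rfloor-p\lfloor\theta(s)/p\rfloor.\tag{1}$$

This is congruent to the old length modulo $p$. It is within $p$ of $(2\lambda(s')-2\lambda(s)-1)M$, so it is positive.

**Lemma 5.4.**

1. *Removing a non-busy cell from the domain of $\lambda$ does not change $u^\lambda$.*
2. *If $\lambda$ is a labeling for both $u$ and $v$, then $\mathrm{ED}_K(u^\lambda,v^\lambda)=\mathrm{ED}_K(u,v)$.*

*Proof.* The gaps on the two sides of a non-busy cell have the same root, so the floors in (1) telescope. This proves the first claim.

For the second, pair all blocks. If corresponding gaps always have the same root, they receive the same lengths, and Lemma 5.3 applies. Otherwise consider the first gaps with different roots. Their left margins occupy equal intervals in $u,v$, and also in $u^\lambda,v^\lambda$. By Lemma 3.2 both distances are at least $K$. ∎

We now choose the labeling. The *weight* $\omega_u(s)$ of the first and the last cell is $K$. For any other cell it is the least edit distance from the cell to a periodic string, capped at $K$. Exactly the busy cells have positive weight.

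**Lemma 5.5.** *A cell of weight $\omega<K$ can be made periodic by $\omega$ edits that avoid its first and last $W$ letters.*

*Proof.* Align the cell optimally with a nearest periodic string. By Lemma 3.2(1), there are $3P$ consecutive matches among letters $W+1,\dots,2W$, and also in the corresponding range at the other end. Perform only the edits between these two stretches. The first and last $2W$ letters of the cell are periodic because the grid is clear. So the result is periodic by Proposition 3.1(2). ∎

Weights can therefore be computed in polynomial time, by trying the prefixes of the periodic extension of the first $W$ letters.

Give every pair $(s,i)$ an independent uniform priority in $[0,1]$. Cell $s$ *owns* the pairs with $1\le i\le\omega_u(s)$. Build a binary search tree on the busy cells: the owner of the least priority goes on top, and the cells on each side are treated recursively. The *address* $\mathrm{ad}_u(s)$ is the sequence of left and right turns leading to $s$. Define

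$$\mathrm{Tag}(u)=\{(s,\mathrm{ad}_u(s),i):1\le i\le\omega_u(s)\}.$$

Let $h=\lceil40\log K\rceil$. Say that $u$ is *accepted* if the grid is $3W$-clear for $u$ and all addresses have length at most $h$. In that case let $\lambda_u(s)$ be the in-order rank of $\mathrm{ad}_u(s)$ in the complete binary tree of depth $h$. Put $\hat u=u^{\lambda_u}$. By (1),

$$|\hat u|\le3M2^{h+1}=K^{O(1)}.$$

**Lemma 5.6.** *If $u,v$ are accepted and $\delta=|\mathrm{Tag}(u)\triangle\mathrm{Tag}(v)|$, then*

$$|\mathrm{ED}_K(\hat u,\hat v)-\mathrm{ED}_K(u,v)|\le2\delta.$$

*Proof.* We may assume $\delta<K$. Let $T$ consist of the cells that are busy in only one string or have different addresses in the two. Their total weights satisfy $\omega_u(T)+\omega_v(T)\le\delta$. So $T$ contains no cell of weight $K$, and $u,v$ have the same last cell. Outside $T$ the labelings $\lambda_u,\lambda_v$ have a common restriction $\lambda$.

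Make the cells of $u$ in $T$ periodic by Lemma 5.5. The result $u_*$ satisfies $\mathrm{ED}(u,u_*)\le\omega_u(T)$. Every window affected by an edit lies inside a cell that was made periodic. Hence every irregular position of $u_*$ is within $K$ of an irregular position of $u$ in a cell outside $T$.

The grid is thus $2W$-clear for $u_*$, and both $\lambda_u$ and $\lambda$ are labelings for $u_*$. Lemma 5.4 gives

$$\mathrm{ED}_K(\hat u,u_*^{\lambda})=\mathrm{ED}_K(u^{\lambda_u},u_*^{\lambda_u})=\mathrm{ED}_K(u,u_*)\le\omega_u(T).$$

Define $v_*$ in the same way. Lemma 5.4 also gives $\mathrm{ED}_K(u_*^\lambda,v_*^\lambda)=\mathrm{ED}_K(u_*,v_*)$. The claim follows from the triangle inequality. ∎

**Lemma 5.7.** *Suppose $\mathrm{ED}(u,v)=1$ and each string has at most $2m$ aperiodic windows.*

1. *Both are accepted with probability at least $1-1/K$.*
2. *For any grid that is $3W$-clear for both, $\mathbb E\,|\mathrm{Tag}(u)\triangle\mathrm{Tag}(v)|=O(\log K)$.*

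*Proof.* (1) Each string has at most $3m$ irregular positions. The grid fails to be $3W$-clear for one of them with probability at most $6m(6W+1)/M\le1/(2K)$.

For a clear grid, the total weight of a string is at most $N=3mK$. Scan the owned pairs outward from a cell $s$, once to the left and once to the right. Each ancestor of $s$ owns a running minimum of one of these scans. The number $Z$ of running minima in a scan satisfies $\mathbb E\,2^Z\le\prod_{i\le N}(1+1/i)=N+1$. So $s$ has depth above $h$ with probability at most $2(N+1)2^{-h/2}$. A union bound over at most $6m$ cells proves (1).

(2) The strings have the same last cell. Consider an inner cell $s$ occupying $(a,b]$. Except for at most two cells near the edit, $v(a,b]$ is a substring of $u(a-1,b+1]$, and vice versa. If $\omega_u(s)<K$, the edits of Lemma 5.5 make all of $u(a-1,b+1]$ periodic, and they lie inside this copy of $v(a,b]$. Thus $\omega_v(s)\le\omega_u(s)$, and equality follows by symmetry.

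Each exceptional cell changes by at most two edits. So the weight vectors differ by at most four unit steps. Tags are determined by weights and priorities, so it suffices to treat one step.

Suppose cell $s$ acquires one new pair, giving weights $\omega$. Let $\omega[s,s']$ be the total weight of the cells from $s$ to $s'$ inclusive. The address of $s'$ changes only if the new pair has the least priority in some recursive range containing $s'$. That range contains all cells from $s$ to $s'$, so the probability is at most $1/\omega[s,s']$. The expected change in the tags is at most

$$1+2\sum_{s'}\frac{\omega(s')}{\omega[s,s']}.$$

On each side of $s$, the sum is bounded by the harmonic number of the total weight, which is $O(\log K)$. ∎

### 5.4 Proof of Theorems 5.1 and 1.2

*Proof of Theorem 5.1.* We first define a function $E_t$ for use on pieces. If $u$ is not accepted, let $E_t(u)=(0,u)$. Otherwise let

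$$E_t(u)=\big(1,\ \mathrm{OR}_{\lceil t/2\rceil}(\hat u),\ \mathrm{Tag}(u)\cap\mathcal R\big).$$

Here $\mathrm{OR}$ uses $N=3M2^{h+1}$, and $\mathcal R$ contains each triple independently with probability $\min(1,16\log K/t)$.

Let $u,v$ be any strings with $\mathrm{ED}(u,v)\ge t$. If one is not accepted, their values differ. Otherwise Lemma 5.6 shows that $\mathrm{ED}(\hat u,\hat v)\ge t/2$, or that at least $t/4$ tags differ. In either case

$$\Pr[E_t(u)=E_t(v)]\le K^{-4}.\tag{2}$$

For $u,v$ as in Lemma 5.7, that lemma, Lemma 5.6 and Theorem 4.1 give

$$\Pr[E_t(u)\ne E_t(v)]\le\frac1K+\frac{\gamma(N)^{O(1)}\,O(\log K)}t+\frac{O(\log^2K)}t\le\frac{D_0}t,$$

where $D_0=\gamma(K)^{O(1)}$. We may use $\mathrm{ED}_K$ in Theorem 4.1 here because $t\le K$ and a probability is at most $1$.

Now let $u,v$ be tame with $\mathrm{ED}(u,v)\le K$. All strings on a shortest edit path between them have at most $m+4PK\le2m$ aperiodic windows. Summing along the path gives

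$$\Pr[E_t(u)\ne E_t(v)]\le D_0\,\mathrm{ED}(u,v)/t.\tag{3}$$

We combine the pieces by sampling precisions, an idea from [AKO10]. Apply CUT to $x$ to get pieces $x_s$. For every index $s$ and every power of two $\tau\le t$, choose $(s,\tau)$ independently with probability $\min(1,16\tau\log K/t)$. Form the list consisting of the number of pieces and the values $E_\tau(x_s)$ for the chosen pairs. Let $F_t(x)$ be a random hash of this list to $\lceil5\log K\rceil$ bits.

Property (1) is trivial when $d=\mathrm{ED}(x,y)>K$. For $d\le K$, Lemma 5.2 and (3) bound the probability by

$$\frac dK+\sum_\tau\frac{16\tau\log K}{t}\cdot\frac{D_0\,d}\tau=O(D_0\log^2K)\,\frac dt.$$

For property (2), fix the pieces. We may assume that their numbers agree. Then $\sum_s\mathrm{ED}(x_s,y_s)\ge t$, whether or not the decompositions are compatible. For each unequal pair, let $\tau_s$ be the largest power of two not exceeding $\mathrm{ED}_t(x_s,y_s)$. Since $\sum_s\tau_s\ge t/2$, some $(s,\tau_s)$ is chosen except with probability $K^{-8}$. By (2) and the final hash, the total collision probability is at most $K^{-8}+K^{-4}+K^{-5}\le K^{-3}$. ∎

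*Proof of Theorem 1.2.* Take $K=O(k)$ with $K\ge k$. The sum $\sum_\tau\tau\Pr[F_\tau(x)\ne F_\tau(y)]$ over powers of two $\tau\le k$ is an $L_1$ metric. Each of its $O(\log k)$ terms is at most $D\cdot\mathrm{ED}_k(x,y)$. For $x\ne y$, the term with the largest $\tau\le\mathrm{ED}_k(x,y)$ is at least $\mathrm{ED}_k(x,y)/4$. ∎

## 6 Sketch-and-recover scheme for edit distance

We describe the scheme for Theorem 1.1(1). Section 7.3 gives the changes needed for part (2).

### 6.1 Parameters and records

Let $c$ be a large constant, and let $k_0$ be a sufficiently large constant. Put

$$K=\max(k,k_0)^2,\qquad t^*=\lceil100Dk\rceil,\qquad B=\lceil\gamma(K)\rceil,\qquad R=\lceil c\log K\rceil.$$

Since $D=K^{o(1)}$, we have $t^*\le K/100$. The thresholds are $t_j=\min(B^j,t^*)$ for $0\le j\le J$, where $J$ is the first index with $t_J=t^*$. Starting from $L_0=0$, define

$$L_j'=L_{j-1}+cH^3DB,\qquad L_j=cRL_j',\qquad\kappa_j=\lceil100L_j't_j\rceil,\qquad\kappa=\lceil100L_Jt^*\rceil.$$

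Give every symbol a random *name* in $\{1,\dots,K^8\}$, and choose $\alpha\in[0,1)$ uniformly. The *record* $\mathrm{Rec}(f)$ of a string $f$ is a set of items. One header item lists the names of the symbols of the first $2H+1$ top nodes, or of all top nodes if there are fewer. For every $A\in\mathrm{Sym}(f)$ there is an item containing:

- the name of $A$, its kind (letter, pair or run), and the names of its constituents;
- $\min(e,3M)$, if $A$ is a run with exponent $e$;
- a bit telling whether the substring below $A$ contains an aperiodic window;
- $|A|\bmod M$, and $\alpha|A|\bmod1$ rounded to a multiple of $K^{-42}$.

Every item has $O(\log^2K)$ bits. The item of a symbol does not depend on $f$, so Corollary 4.4 gives

$$|\mathrm{Rec}(f)\triangle\mathrm{Rec}(g)|\le8H^2\,\mathrm{ED}(f,g).\tag{4}$$

Section 8.2 gives a procedure COMPARE that computes $\mathrm{ED}_K(f,g)$ from two records. Below, $\nu$ denotes a random function from indices to $\{1,\dots,K^3\}$.

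### 6.2 Pseudo-code for the sketching algorithm

Let $\mathrm{CODE}_0(u)=\emptyset$.

> **$\mathrm{CODE}_j(u)$, for $j\ge1$.** For each *trial* $r=1,\dots,R$:
>
> 1. Parse $u$. Mark each symbol independently with probability $q_j=1/(1000H^2t_j)$.
> 2. Cut $u$ at the right end of every node with a marked symbol. This gives *fragments* $u_0,u_1,\dots$, of which the last may be empty.
> 3. For a fragment $f$, let $\Psi(f)$ be the disjoint union of $\mathrm{CODE}_{j-1}(f)$ and $\{F_{t_{j-1}}(f)\}\times\mathrm{Rec}(f)$. The record comes from parsing $f$ on its own, with the randomness of step 1.
> 4. Let $\Theta_r=\mathrm{tab}_{\kappa_j}\big(\biguplus_i\{\nu(i)\}\times\Psi(u_i)\big)$.
>
> Output the set of items $(r,a,\Theta_r[a])$, over all trials $r$ and table indices $a$.

Different trials use independent randomness, including in the recursive calls. Within a trial the random ingredients are independent of one another, and all fragments share them.

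> **SKETCH$(x)$.** Apply CUT to get pieces $x_0,x_1,\dots$. Output
>
> $$F_{t^*}(x)\qquad\text{and}\qquad\mathrm{tab}_\kappa\Big(\biguplus_s\{\nu(s)\}\times\mathrm{CODE}_J(x_s)\Big).$$

### 6.3 Pseudo-code for the recovery algorithm

The input of $\mathrm{DECODE}_j$ is the difference of $\mathrm{CODE}_j(u)$ and $\mathrm{CODE}_j(v)$. It determines the difference of the two tables in every trial.

> **$\mathrm{DECODE}_j$.** If $j=0$ or the input is empty, return $0$. Otherwise, for each trial:
>
> 1. List the items in the difference of the tables, and group them by their $\nu$-value.
> 2. If a group has record items with two different fingerprints, apply COMPARE to the two records. Otherwise apply $\mathrm{DECODE}_{j-1}$ to the group's code items.
> 3. Add the answers of the groups.
>
> Return the most frequent sum.

> **RECOVER.** If the two values of $F_{t^*}$ differ, return LARGE. Otherwise list the items in the difference of the tables, group them by their $\nu$-value, and apply $\mathrm{DECODE}_J$ to each group. Return the sum of the answers if it is at most $k$, and LARGE if not.

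A step that meets malformed data or exceeds its time bound returns an arbitrary value.

## 7 Analysis of the sketch-and-recover scheme

### 7.1 Time and space analysis

We have $J=O(\sqrt{\log K/\log\log K})$, so $(cR)^J=\gamma(K)^{O(1)}$. It follows that

$$L_J\le J(cR)^J\cdot cH^3DB=\gamma(K)^{O(1)}.$$

The items of $\mathrm{CODE}_j$ have $w_j=O(w_{j-1}+\log^2K)$ bits, so $w_J=2^{O(J)}\log^2K$. The sketch therefore has $O(\kappa(w_J+\log\kappa))=k\,\gamma(k)^{O(1)}$ bits.

There are $R^J=\gamma(K)^{O(1)}$ sequences of nested trials. Each cuts the input into polynomially many fragments, so sketching takes polynomial time.

During recovery, the total number of items does not grow from one depth of the recursion to the next, by the remark after Theorem 4.2. Each call of COMPARE takes time $K^{O(1)}$. Recovery needs only $O(\log K)$ bits of each $\alpha$, together with the hash functions of the tables. For these, $K^{O(1)}$-wise independence suffices, since common items cancel under any hash function. So recovery takes time $k^{O(1)}$.

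### 7.2 Reduction to the main lemma

**Lemma 7.1 (Main Lemma).** *Let $u,v$ be tame with $d=\mathrm{ED}(u,v)\le K$, and let $0\le j\le J$.*

1. *$\mathbb E\,|\mathrm{CODE}_j(u)\triangle\mathrm{CODE}_j(v)|\le L_jd$.*
2. *If $d<t_j$, then $\mathrm{DECODE}_j$ returns $d$ with probability at least $1-K^{-2}$.*

*Proof of Theorem 1.1(1), assuming Lemma 7.1.* Let $d=\mathrm{ED}(x,y)$. If $d\ge t^*$, the fingerprints differ with probability at least $1-K^{-3}$, and the answer LARGE is correct.

Suppose $d<t^*$. The conclusion of Lemma 5.2 holds with probability at least $0.99$. Fix pieces for which it holds. Equal pairs cancel in the difference of the tables, and fewer than $K$ pairs are unequal. The computed sum is $d$ unless one of the following happens.

- Two unequal pairs have the same $\nu$-value. This has probability at most $1/K$.
- Their codes differ in more than $\kappa$ items in total. By Lemma 7.1(1) and Markov's inequality, this has probability at most $0.01$.
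- Listing fails although neither of the above occurs. This has probability at most $0.01$.
- $\mathrm{DECODE}_J$ errs on some unequal pair. This has probability at most $1/K$.

If $d>k$ and the sum is correct, the output is LARGE whatever the fingerprints are. If $d\le k$, the fingerprints differ with probability at most $Dk/t^*\le0.01$. In every case the error probability is below $1/3$. ∎

### 7.3 Recovering the edit operations

For Theorem 1.1(2) we make three changes.

First, records contain letters and exponents in full. When names do not collide, a record with at most $2H+1$ top nodes determines its string. COMPARE expands the two strings and finds their script by dynamic programming.

Second, we use the index $i$ itself in place of $\nu(i)$, and add location items as in [BZ16, KS24]. Suppose a decomposition $u_0,u_1,\dots$ is being stored in a table, in CODE or in SKETCH. It has at most $n+1$ parts. For every dyadic interval $I\subseteq[0,2^{\lceil\log(n+1)\rceil})$ of size at least two, add the item

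$$\Big(I,\ \sum_{i\text{ in the left half of }I}|u_i|,\ \text{a random }O(\log n)\text{-bit hash of }(u_i)_{i\in I}\Big).$$

For compatible decompositions, these items cancel unless $I$ contains the index of an unequal pair. So each unequal pair adds $O(\log n)$ items to the difference. Except with probability $1/K$, the hashes differ for all such $I$, and then both versions of each such item are listed. The starting position of $u_i$ is the sum of the stored lengths over the intervals that have $i$ in their right half.

Third, the decoders return scripts. Instead of adding distances, they shift the scripts of the unequal pairs by their starting positions and concatenate them. For compatible decompositions this gives the canonical script. All successful trials therefore agree, and the majority vote remains valid.

Add $c\log n$ to each $L_j'$, and to $L_J$ in the definition of $\kappa$. The proofs in Sections 7.2 and 8 then apply, with one additional failure probability of $1/K$ for the table under consideration. Both $L_J$ and $w_J$ become $\gamma(k)^{O(1)}\log n$. The sketch has $k\,\gamma(k)^{O(1)}\log^2n$ bits, and both algorithms take time $n^{O(1)}$.

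## 8 Proof of Lemma 7.1

We use two lemmas, proved in the subsections below.

**Lemma 8.1.** *Let $u,v$ be tame with $1\le d=\mathrm{ED}(u,v)\le K$. In a trial of $\mathrm{CODE}_j$, the following holds with probability at least $1-d/(100t_j)$ over the parse and the marks. The decompositions are compatible, and every fragment in an unequal pair has at most $2H+1$ top nodes and $O(H^3t_j)$ distinct symbols.*

**Lemma 8.2.** *Fix the randomness of the parse. Let $f,g$ be tame, each with at most $2H+1$ top nodes and at most $K^2$ distinct symbols. With probability at least $1-K^{-2}$ over the names and $\alpha$, COMPARE computes $\mathrm{ED}_K(f,g)$ from their records in time $K^{O(1)}$.*

*Proof of Lemma 7.1.* We use induction on $j$. The cases $j=0$ and $d=0$ are trivial.

Consider one trial, and fix a parse and marks for which the conclusion of Lemma 8.1 holds. The fragments are tame, and their distances $d_i=\mathrm{ED}(u_i,v_i)$ sum to $d$. All other randomness is independent of the fragments.

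If the fingerprints of $u_i$ and $v_i$ agree, (4) bounds the number of differing record items. If they disagree, all $O(H^3t_j)$ record items differ. By induction and Theorem 5.1,

$$\mathbb E\,|\Psi(u_i)\triangle\Psi(v_i)|\le L_{j-1}d_i+8H^2d_i+O(H^3t_j)\frac{Dd_i}{t_{j-1}}\le L_j'd_i.\tag{5}$$

By additivity, the two tables differ in $O(L_j'd)$ entries in expectation. When the conclusion of Lemma 8.1 fails, they still differ in only $O(\kappa_j)$ entries. This case contributes $O(\kappa_j)\cdot d/(100t_j)=O(L_j'd)$ to the expectation. Summing over the $R$ trials proves (1).

Now let $d<t_j$. Three failures have probability at most $0.01$ each:

- the conclusion of Lemma 8.1 does not hold;
- more than $\kappa_j$ items differ, by (5) and Markov's inequality;
- listing fails.

The $\nu$-values of the unequal pairs collide with probability at most $1/K$. If none of these events occurs, the decoder sees the difference of $\Psi(u_i)$ and $\Psi(v_i)$ for every unequal pair.

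Records are nonempty. So two fingerprints appear in a group exactly when the fingerprints of the pair differ, and in that case both records appear in full. The pair therefore contributes $d_i$ unless one of the following occurs:

- COMPARE errs on the two records;
- $d_i\ge t_{j-1}$ and the fingerprints agree;
- $d_i<t_{j-1}$ and $\mathrm{DECODE}_{j-1}$ errs.

A pair with an empty group contributes $0$, just as $\mathrm{DECODE}_{j-1}$ would, so this case is covered. The three events have total probability at most $3K^{-2}$, and there are fewer than $K$ unequal pairs.

Each trial is thus correct with probability at least $0.97-4/K\ge3/4$. A Chernoff bound over the $R$ trials proves (2). ∎

### 8.1 Proof of Lemma 8.1

By Lemma 4.5, except with probability $2K^{-2}$, each of $u,v$ has at most one top node. Fix such a parse. By Lemma 4.3, every substring of $u$ or $v$, parsed on its own, has at most $2H+1$ top nodes.

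Apply Corollary 4.4 to the canonical alignment. Except with probability $6H^2dq_j=0.006\,d/t_j$, no exceptional node has a marked symbol. Then every marked node has a marked twin, and the last letters of the two are matched. This gives an order-preserving bijection between the cuts of $u$ and those of $v$, with corresponding cuts on the alignment. So the decompositions are compatible.

It remains to count symbols. Put $N=\lceil3\ln K/q_j\rceil=O(H^3t_j)$. Fix an exposed letter, say the $i$-th letter of $u$. List the nodes with right end at least $i$ by increasing right end, and list the other nodes by decreasing right end. In either list, the probability that there are $N$ distinct symbols and the first $N$ are all unmarked is at most $K^{-3}$.

Outside these two events, fewer than $2N$ symbols label nodes that end strictly inside the fragment $f$ containing our letter. At most $H+1$ nodes end at the right end of $f$. By Lemma 4.3, all but $H(H+1)$ nodes of the parse of $f$ have twins among these nodes. Hence $|\mathrm{Sym}(f)|\le2N+O(H^2)=O(H^3t_j)$.

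Summing over the exposed letters, the total failure probability is at most

$$2K^{-2}+0.006\,d/t_j+8dK^{-3}\le d/(100t_j).\qquad∎$$

### 8.2 Proof of Lemma 8.2

Except with probability $2K^{-4}$, the symbols of $f$ and $g$ have distinct names. COMPARE then knows both parse trees up to a common renaming of the letters, except that exponents are capped at $3M$. It proceeds in three steps.

*Finding the busy cells.* Call a node *flagged* if it contains an aperiodic window. Each level has at most $m$ flagged nodes. The parent of a flagged node is flagged and has at most $m$ children, since all children of a run are equal. So the flagged nodes can be enumerated from the top down.

The *anchors* of $f$ are position $0$, the right ends of the top nodes, and the right ends of the first $m$ children of each flagged node. There are at most $K^{15}$ anchors. Each is a known sum of at most $K^8$ lengths of symbols, so it is known modulo $M$.

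Every irregular position is within $2P$ of an anchor. This is clear near the ends of $f$, and for aperiodic windows that cross the end of a top node. For any other aperiodic window, take the lowest node containing it. The window starts in some $i$-th child and crosses the right end of that child. If $i>2$, the node is a run, and a copy of the window starts in each earlier child. Hence $i\le m$.

The $M$ letters on either side of an anchor are unaffected by capping exponents at $3M$, so they can be read from the tree. COMPARE thus finds the residues modulo $M$ of all irregular positions of $f$ and $g$. Since $4m(4W+1)<M$, it can choose a grid that is $2W$-clear for both strings. Every busy cell then contains an anchor, from which its contents can be read.

*Testing which cells coincide.* Anchors $i,i'$, from the same string or from different strings, lie in cells with the same index exactly when $i-i'=b$, where

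$$b=((i+\rho)\bmod M)-((i'+\rho)\bmod M)$$

is known. From the records, COMPARE computes $\alpha(i-i'-b)\bmod1$ with error at most $3K^{-34}$. It declares the indices equal if the result is within $3K^{-34}$ of an integer.

Equal indices always pass this test. For unequal indices the true value is uniform modulo $1$, so they pass with probability at most $12K^{-34}$. There are at most $2K^{30}$ tests, and none depends on $\alpha$ for its choice. All are therefore correct except with probability $24K^{-4}$.

The order of the anchors within each string is known from its tree. So COMPARE now has the two ordered lists of busy cells, and knows which cells have the same index.

*Building short strings.* If the last cells have different indices, the lengths of $f$ and $g$ differ by more than $K$, and the answer is $K$. Otherwise frame each string by its busy cells, and pair the cells with equal indices. This puts $f,g$ in register. The roots of the gaps are visible in the margins. If two gaps between the same consecutive pairs have different roots, the answer is $K$ by Lemma 5.3(1).

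In the remaining case, give every gap its shortest possible length, which its margins determine. Consider two consecutive pairs, with common root length $p$ between them. Let $\ell$ and $\ell'$ be the resulting numbers of letters between the paired blocks in the two strings. The original numbers were equal, so $\ell\equiv\ell'\pmod p$.

Between these pairs, lengthen the last gap of $f$ and the first gap of $g$ by multiples of $p$, until both numbers equal the least possible value that is at least $\ell+\ell'$. The unpaired blocks of $f$ now lie in the first gap of $g$, and those of $g$ lie in the last gap of $f$.

Doing this for all consecutive pairs gives refills $f',g'$ of length $K^{O(1)}$ that are in register under the same pairing. COMPARE computes $\mathrm{ED}_K(f',g')$ by dynamic programming. By Lemma 5.3(2), this equals $\mathrm{ED}_K(f,g)$. ∎

This completes the proof of Theorem 1.1.

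## 9 A limit on the method

Our sketch stores a code in a lookup table. If one edit changes $L$ items of $w$ bits in expectation, this takes $\Omega(kLw)$ bits. The next theorem shows that no better code can make $Lw$ polylogarithmic while still revealing the edit operations. It is not a lower bound for arbitrary sketches.

**Theorem 9.1.** *Let $\Phi$ be a randomized map from strings of length at most $k$, over an alphabet of size $k$, to sets of $w$-bit items. Suppose that for all $u,v$:*

- *$\mathbb E\,|\Phi(u)\triangle\Phi(v)|\le L\cdot\mathrm{ED}(u,v)$;*
- *with probability at least $2/3$, a decoder that sees the randomness and the difference of $\Phi(u)$ and $\Phi(v)$ outputs an optimal sequence of edit operations from $u$ to $v$.*

*Then $Lw\ge\gamma(k)^{\Omega(1)}$ for all sufficiently large $k$.*

We use the following consequence of the proposition "Recursive properties" in [OAI26, Section 3] and the estimates in Section 4.1 there. Theorems 1.1 and 1.2 do not depend on it.

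**Theorem 9.2** ([OAI26]). *For every sufficiently large $j$ there are a finite abelian group $\Gamma$, an element $g\in\Gamma$, an integer $N$ with $100^j\le N\le2^{O(j^2\log j)}$, and strings $Y(z)$, $z\in\Gamma$, of length $N$ over at most $N$ letters, such that:*

1. *$\mathrm{ED}(Y(z),Y(z+g))\ge\delta:=24^{-j}N/2$ for all $z$.*
2. *If $\psi:\Gamma\to\ell_1$ satisfies $\|\psi(z+e)-\psi(z)\|\le\max_{z'}\mathrm{ED}(Y(z'+e),Y(z'))$ for all $z,e$, then $\mathbb E_z\|\psi(z+g)-\psi(z)\|\le4(10j)^{-j}N$.*

*Proof of Theorem 9.1.* Choose $j=\Theta(\sqrt{\log k/\log\log k})$ so that $2N^2\le k$, and put $a=\lfloor\delta/8\rfloor$. Let $S_1,\dots,S_N$ be strings of length $a$ over new letters. The $i$-th letter of $S_t$ is $(t,i,b_{t,i})$, where the $b_{t,i}$ are independent random bits. Define

$$X(z)=Y(z+g)\,S_1\,Y(z+2g)\,S_2\cdots Y(z+Ng)\,S_N.$$

The length and the alphabet size are at most $k$. Aligning equal $Y$-strings shows that

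$$\mathrm{ED}(X(z),X(z+g))\le2N+(N+1)a\le N\delta/4.$$

A letter of $S_t$ can only be matched to itself. If an alignment matches a letter of $S_{t-1}$ and a letter of $S_t$, it pays at least $\delta$ between them, by Theorem 9.2(1). If fewer than $N/4$ of the $S_t$ were entirely unmatched, the cost would be at least $(N/2-1)\delta>N\delta/4$. So every optimal sequence of operations writes at least $Na/4$ of the new letters, and thereby reveals their bits.

Fix $z$ and the randomness of $\Phi$. There are at most $2^{Na/8}$ differences with at most $Na/(24w)$ items. The output of the decoder on any one of them correctly reveals $Na/4$ random bits with probability at most $2^{-Na/4}$. The probability of succeeding from such a small difference is thus at most $2^{-Na/8}\le1/6$. Averaging over $\Phi$ and the bits,

$$\mathbb E\,|\Phi(X(z))\triangle\Phi(X(z+g))|\ge\frac{Na}{48w}.$$

The function $\mathbb E\,|\Phi(X(z))\triangle\Phi(X(z'))|/(LN)$ is an $\ell_1$ pseudometric on $\Gamma$. Editing the $N$ strings $Y(\cdot)$ separately shows that it satisfies the hypothesis of Theorem 9.2(2). Hence $a/(48Lw)\le4(10j)^{-j}N$, and

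$$Lw\ge\Omega\big((10j/24)^j\big)=\gamma(k)^{\Omega(1)}.\qquad∎$$
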